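# Localization for power-law random band matrices, and a polynomial localization length on strips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that real symmetric power-law random band matrices are localized for every decay exponent α > 1, every bandwidth and every energy, with eigenvector tails of typical size |x−y|^{−α}. This is the localized side of the transition predicted by Mirlin, Fyodorov, Dittes, Quezada and Seligman in 1996. The same theorem shows that the Anderson model on a strip of width W has localization length at most polynomial in W. The proof uses the block path-sum of Giscard, Thwaite and Jaksch, with the dressed weights controlled by a bounded martingale.

## 1. Introduction

### Previous results

**Power-law random band matrices.** These are real symmetric matrices with independent centred Gaussian entries of variance
$$(1+\mathbf 1_{x=y})\,(1+|x-y|/W)^{-2\alpha},\qquad W\ge1 .$$
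Mirlin et al. [2] predicted a transition at α = 1: for α > 1 all states should be localized with power-law tails, however large W is.

Fan, Yang and Yin [3] proved the predicted *lower* bounds on the localization length, for the complex Gaussian ensemble. The known localization results cover neighbouring situations:

- small off-diagonal entries, by Aizenman and Molchanov [4];
- finite-range band matrices, from Schenker [5] to the sharp bound W² of Drogin [6];
- deterministic hopping |x−y|^{−r} at every disorder, for r > 8 by Jakšić and Molchanov [7] and for r > 3/2 by Jiang and Shi [8].

To my knowledge, localization of the power-law ensemble at all bandwidths was not known for any α.

**Strips.** The localization length of the Anderson model on ℤ×{1,…,W} is conjectured to be polynomial in W [6, §1], and indeed of order W [10]. The best previous upper bound, due to Bourgain [9] for bounded densities, is exp(W(log W)^{O(1)}).

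### New results

Fix α > 1 and A ≥ 2. Let H be a random real symmetric matrix indexed by Λ, an interval of ℤ or a cycle (with the cyclic distance). Call H **admissible** if its entries on and above the diagonal are independent, and:

- **(H1)** $\mathbb E H_{xy}^2\le A(1+|x-y|)^{-2\alpha}$, and $\mathbb EH_{xy}=0$ when $|x-y|>A$.
- **(H2)** $V_x:=H_{xx}$ has a density $\rho_x$ whose total variation on ℝ is at most A. In particular $\rho_x\le A$.

The power-law ensemble is admissible with $A=2W^{2\alpha}$.

**Theorem 1.** *There are $s\in(0,1)$ and $c,C>0$, depending only on α, with the following property. Let H be finite and admissible, with orthonormal eigenbasis $(\varphi_k)$. For all $x,y\in\Lambda$, $E\in\mathbb R$ and $R\ge1$:*

(a) $\ \mathbb E\,|(H-E)^{-1}(x,y)|^s\le A^C(1+|x-y|)^{-\alpha s}$;

(b) $\ \mathbb E\sum_k\varphi_k(x)^2\sum_{|u-x|>R}\varphi_k(u)^2\le A^CR^{-c}$;

(c) $\ \mathbb E\sum_k\varphi_k(x)^2\,|\varphi_k(y)|^s\le A^C(1+|x-y|)^{-\alpha s}$.

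(d) *Moreover, an admissible matrix on ℤ is almost surely essentially self-adjoint on finitely supported vectors, and has pure point spectrum.*

Averaging (b) over x shows that all but an expected fraction $2A^CR^{-c}$ of the eigenvectors have half their mass within distance R of a single site. The power-law ensemble therefore has localization length at most polynomial in W, uniformly in the matrix size.

Now consider the adjacency operator of ℤ×{1,…,W} plus an i.i.d. potential. Let $\gamma_W(E)$ be its smallest nonnegative Lyapunov exponent, the inverse localization length.

**Theorem 2.** *Suppose the potential has finite variance and a density ρ of bounded variation, for example uniform or Gaussian. Then $\gamma_W(E)\ge c_\rho W^{-C}$ for all W and all $E\in\mathbb R$, where $c_\rho>0$ and C is an absolute constant.*

The powers of W obtained here are not the conjectured optimal ones. Complex Hermitian matrices are not treated, because identity (10) below uses the symmetry of the resolvent.

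### Method

Giscard, Thwaite and Jaksch [1] partition a matrix into blocks of arbitrary sizes and exactly resum all closed walks on the graph of blocks. A block of the inverse becomes a sum over self-avoiding paths, each visited block carrying a *dressed weight*, which is a matrix continued fraction. No small parameter is needed.

We use the case of a chain. Let H be symmetric and block tridiagonal, with blocks $I_0,\dots,I_N$. Let $F_j$ be the $I_j\times I_j$ block of $(H|_{I_0\cup\dots\cup I_j}-z)^{-1}$. The transpose of the formula in [1, §3.2] reads
$$F_j=[H_{jj}-z-H_{j,j-1}F_{j-1}H_{j-1,j}]^{-1},\qquad
(H-z)^{-1}_{N,0}=(-1)^NF_NH_{N,N-1}F_{N-1}\cdots H_{1,0}F_0. \tag{1}$$

We show that for long blocks each step of this product is a contraction in a weighted norm (§§3–4). We then bound the resolvent in ℓ² (§5). Finally we restore the couplings that skip a block, which produce the exponent α (§6).

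The contraction comes from a new martingale argument. It uses Lloyd's observation that a Cauchy average acts as absorption [11], and the notion of an analytic martingale [12]. Cheap collective shifts of the disorder are familiar from Mermin–Wagner-type arguments such as [5]. Splitting a density into components of finite Fisher information also appears in [8]. Section 5 is a quantitative form of the Thouless criterion.

## 2. Tools

**Conventions.** Constants $c,C>0$ depend only on α and on auxiliary exponents that are eventually fixed in terms of α. We write $X\lesssim Y$ for $X\le A^CY$.

An event is **L-likely** if its complement has probability $\lesssim L^{-c}$. Such a claim is vacuous when L is below a fixed power of A, so in proving it we may assume that L exceeds any such power. We round large parameters such as $L^\theta$ down to integers where needed.

Throughout, $z=E+i\varepsilon$ with $0<\varepsilon\le1$, and
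$$G=(H-z)^{-1},\qquad \lambda=\log(3/\varepsilon),\qquad \delta=\alpha-1 .$$
The basis vectors are $e_x$, and vectors on subintervals are extended by zero. Admissibility is preserved by restricting to a subinterval, and by setting a fixed symmetric set of off-diagonal entries to zero.

**Folding.** Given x, relabel y as $2|y-x|$ on one side of x and as $2|y-x|-1$ on the other. Fill unused labels with decoupled standard Gaussian sites. Distances grow by a factor of at most 3, so the new matrix is admissible with constant $9^\alpha A$. The label of y is at least $|y-x|$.

So when bounding $Ge_x$ we may assume that x = 0 is the left endpoint of an interval. In §§3–6, Λ is a finite interval.

**Averaging over one site.** Let $H^{(x)}$ be H with x removed, and let ξ be the off-diagonal part of column x. Then $G(x,x)=(V_x-\Sigma(z))^{-1}$, where $\Sigma(z)=z+\xi^T(H^{(x)}-z)^{-1}\xi$ has positive imaginary part. Integrating over $V_x$ alone gives
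$$\mathbb P(|G(x,x)|>t)\le 2A/t,\qquad \mathbb E\operatorname{Im}G(x,x)\le\pi A. \tag{2}$$
These bounds persist if we add to H a diagonal matrix that has nonpositive imaginary part and is independent of $V_x$.

By (2), the averaged spectral measure of $e_x$ has density at most A. This gives Wegner's estimate and a logarithmic bound:
$$\mathbb P(\operatorname{dist}(E,\operatorname{spec}H)\le d)\le2A|\Lambda|d,\qquad \mathbb E\,|H-z|^{-1}(x,x)\lesssim\lambda. \tag{3}$$

**Lemma 3 (spectral averaging).** *Let $E_k$ be the eigenvalue of $\varphi_k$, and let $g_E=(H-E)^{-1}e_x$. For measurable $\Phi\ge0$, even in its second argument,*
$$\mathbb E\sum_k\varphi_k(x)^2\,\Phi(E_k,\varphi_k)\le A\int\mathbb E\,\Phi\big(E,g_E/\|g_E\|\big)\,dE .$$

*Proof.* Fix all entries except $V_x$. The finite set $\operatorname{spec}H^{(x)}$ has averaged spectral measure zero. Off this set, E is an eigenvalue exactly when $V_x=\Sigma(E)$, and the eigenvector is then $\psi_E=e_x-(H^{(x)}-E)^{-1}\xi$. Its weight at x is $\|\psi_E\|^{-2}=1/\Sigma'(E)$. Substitute $V_x=\Sigma(E)$ in the integral over $V_x$, and note that $g_E$ is a multiple of $\psi_E$. ∎

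An **absorber** consists of a number $\eta\ge0$ and a random set $S\subset\Lambda$ such that the pairs $(V_u,\mathbf 1_S(u))$ are independent of each other and of the off-diagonal entries. Put $G_S=(H-i\eta\mathbf 1_S-z)^{-1}$, so that $G_\emptyset=G$.

**Lemma 4 (factorization).** *There is a real matrix $0<D\le\varepsilon^{-1/2}$, determined by (H,S), such that $G_S=DUD$ with $\|U\|\le1$. The numbers $a_u=\|De_u\|^2$ satisfy $\mathbb Ea_u\lesssim\lambda$. If Y is real symmetric and $\|DYD\|\le\frac12$, then*
$$(H+Y-i\eta\mathbf 1_S-z)^{-1}=D\tilde UD\quad\text{with }\|\tilde U\|\le2 .$$

*Proof.* Let t be a centred Cauchy variable of scale η. The function $t\mapsto(H+t\mathbf 1_S-z)^{-1}$ is bounded and analytic for $\operatorname{Im}t\le0$. Its mean is therefore its value at $-i\eta$, which is $G_S$.

Put $D^2=\mathbb E_t|H+t\mathbf 1_S-z|^{-1}$. The spectral theorem and Cauchy–Schwarz give $|\langle f,G_Sg\rangle|\le\|Df\|\|Dg\|$, which is the factorization.

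Bound $a_u$ by the sum of its values for $S\cup\{u\}$ and $S\setminus\{u\}$. Both sets are independent of $V_u$, so the second bound in (3) applies. Finally, take $\tilde U=U(1+DYDU)^{-1}$. ∎

We also use a second-moment bound. Let Y be symmetric with zero diagonal and independent centred entries above it. For fixed matrices $T_1,T_2$, orthogonality of the entries gives
$$\mathbb E\|T_1YT_2\|_{HS}^2\le2\sum_{u,v}\mathbb EY_{uv}^2\,\|T_1e_u\|^2\|T_2^*e_v\|^2. \tag{4}$$

## 3. Crossing a cut

A **cut** is a point $b\in\mathbb Z+\frac12$. Let B be the symmetric matrix of those entries of H that join opposite sides of b. Let $G_{<b}$ be the resolvent of H restricted to the sites left of b. For $x<b$,
$$Ge_x=h-GBh,\qquad\text{where } h=G_{<b}e_x. \tag{5}$$

Define
$$w_b(u)=\big(|u-b|+\tfrac12\big)^{-(1+\alpha)/2},\qquad\|f\|_b^2=\sum_uw_b(u)|f(u)|^2 .$$
Since α > 1, both $\sum_uw_b(u)$ and $\sum_bw_b(u)$ are at most C. Also $|f(y)|\le\|f\|_{y+1/2}$.

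Lemma 4 gives $|G_S(v,u)|^2\le a_ua_v$, and we have $\sum_{|v-b|>M}w_b(v)\le CM^{-\delta/2}$. By Cauchy–Schwarz, for every integer $M\ge1$,
$$\mathbb E\|G_Se_u\|_b\lesssim\lambda, \tag{6}$$
$$\mathbb E\min(1,\|G_Se_u\|_b)\lesssim\sum_{|v-b|<M}\mathbb E\min(1,|G_S(v,u)|)+\lambda M^{-\delta/4}. \tag{7}$$

Put $\kappa=\min(\delta/6,1)$ and $\mu=\alpha+5$.

**Lemma 5.** *Let b, b′ be cuts, let $M\ge A$ be an integer, and let $J=\{u\in\Lambda:|u-b|<M\}$. Each of the following holds outside an event of probability $\lesssim\lambda M^{-\kappa}$.*

(i) *Let the vector f be a function of the entries that do not cross b. Then $GBf=Gp+r$, where p is supported in J and*
$$\|p\|_{\ell^1}\le M^{\mu-2}\|f\|_b,\qquad\|r\|_{b'}\le M^{-\kappa}\|f\|_b,\qquad\|r\|\le\varepsilon^{-1/2}M^{-\kappa}\|f\|_b .$$
*Moreover $\|GBf\|_{b'}\le2M^\mu\|f\|_b$.*

(ii) *If $x<b$ and the absorber S lies to the right of b, then $\|G_{<b}e_x\|_b\le4M^\mu\|G_Se_x\|_b$.*

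*Proof.* Write $B=B'+B''$, where B′ contains the entries with $|u-v|\le M$.

*Short couplings.* B′ is supported in $J\times J$. Outside probability $\lesssim1/M$ we have $\sum|B'_{uv}|\le M^3$. Since $|f(v)|\le M^\alpha\|f\|_b$ on J, it follows that
$$\|B'f\|_{\ell^1}\le M^{\mu-2}\|f\|_b\quad\text{for all }f. \tag{8}$$
By (6), outside probability $\lesssim\lambda/M$, both $\|Ge_u\|_{b'}$ and $\|G_{<b}e_u\|_b$ are at most $M^2$ for all $u\in J$.

*Long couplings.* The entries of B″ are centred, with variances at most $AM^{-\delta}w_b(u)w_b(v)$. Take D from Lemma 4 for $(H-B'',S)$; it is independent of B″. Outside probability $\lesssim\lambda M^{-\kappa}$, both $\sum w_b(u)a_u$ and $\sum w_{b'}(u)a_u$ are at most $M^\kappa$.

Let f be any function of $(H-B'',S)$. On the event just described, (4) gives, averaging over B″,
$$\mathbb E\|DB''D\|^2\lesssim M^{2\kappa-\delta},\qquad\mathbb E\|DB''f\|^2\lesssim M^{\kappa-\delta}\|f\|_b^2 .$$
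So outside probability $\lesssim M^{5\kappa-\delta}\le M^{-\kappa}$, we have $\|DB''D\|\le\frac12$ and $\|DB''f\|\le\frac14M^{-2\kappa}\|f\|_b$.

By Lemma 4, $G_SB''f=D\zeta$ with $\|\zeta\|\le\frac12M^{-2\kappa}\|f\|_b$. Since $|(D\zeta)(u)|^2\le a_u\|\zeta\|^2$,
$$\|G_SB''f\|_{b'}\le\tfrac12M^{-\kappa}\|f\|_b,\qquad\|G_SB''f\|\le\varepsilon^{-1/2}M^{-\kappa}\|f\|_b. \tag{9}$$

Part (i) follows with $S=\emptyset$, $p=B'f$ and $r=GB''f$.

For (ii), take $b'=b$ and $f=(H-B''-i\eta\mathbf 1_S-z)^{-1}e_x$. Then $G_Se_x=f-G_SB''f$, so (9) gives $\|f\|_b\le2\|G_Se_x\|_b$. Let χ be the indicator of the sites left of b. The equation for f, restricted to those sites, gives
$$G_{<b}e_x=\chi f+G_{<b}\chi B'f .$$
By (8), the right side has $\|\cdot\|_b$-norm at most $(1+M^\mu)\|f\|_b$. ∎

## 4. A martingale of dressed weights

**Proposition 6.** *Fix K. If $|x-b|\ge L$ and $\varepsilon\ge L^{-K}$, it is L-likely that $\|Ge_x\|_b\le L^{-c}$.*

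*Proof.* Here $\lambda\lesssim\log L$. By (7), with M a small power of L, it suffices to prove the corresponding bound for a single entry. After translation and reflection, we must show that for $y\ge L$ it is L-likely that $|G(y,0)|\le L^{-c}$.

Set
$$N=\lfloor L^{1/14}\rfloor,\qquad\ell=N^{13},\qquad\eta=N/\ell,\qquad S_j=((j-1)\ell,j\ell]\cap\mathbb Z\quad(1\le j\le N).$$

**Step 1: most sites can be shifted cheaply.** For $u\in\bigcup S_j$, let $\tilde\rho=\rho_u\mathbf 1_{[-N,N]}$ and define $\sigma_u$ by
$$\sqrt{\sigma_u(v)}=\inf_{v'}\Big(\sqrt{\tilde\rho(v')}+N\sqrt A\,|v-v'|\Big).$$
Then $\inf_{|v'-v|\le1/N}\tilde\rho(v')\le\sigma_u(v)\le\tilde\rho(v)$. Bounded variation and $\mathbb EV_u^2\le A$ give $\int(\rho_u-\sigma_u)\lesssim1/N$. In particular we may assume $\int\sigma_u\ge\frac12$.

The function $\sqrt{\sigma_u}$ is $N\sqrt A$-Lipschitz and supported in $[-N,N]$. Hence the density $q_u=\sigma_u/\int\sigma_u$ satisfies
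$$q_u\le2\rho_u,\qquad\|(\sqrt{q_u})'\|_2^2\le4AN^3 .$$

Independently for each u, mark u as *good* with probability $\sigma_u(V_u)/\rho_u(V_u)$. Given the marks, the entries of H remain independent, and a good site has density $q_u$. Let $P_j$ be the projection onto the good sites of $S_j$.

Squared Hellinger distance is subadditive over products, and Hellinger distance bounds total variation. So, given the marks, adding $tP_j$ changes the law of H by $\lesssim|t|(\ell N^3)^{1/2}$ in total variation.

Let $t_1,\dots,t_N$ be centred Cauchy variables of scale η, independent of each other and of everything else. Use $\min(1,a)\le\sqrt a$ and $\mathbb E|t_j|^{1/2}\le C\eta^{1/2}$. For each n, the laws of H and $H+\sum_{j\le n}t_jP_j$, each taken jointly with the marks, then differ in total variation by
$$\lesssim N\eta^{1/2}(\ell N^3)^{1/4}=1/N .$$

**Step 2: the martingale.** For $0\le n\le N$ put
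$$G_n=\Big(H+\sum_{j\le n}t_jP_j-i\eta\sum_{j>n}P_j-z\Big)^{-1},\qquad X_n=\frac1{G_n(0,0)+i}.$$
Thus $G_n(0,0)$ is the dressed weight of site 0 when walks are damped in $S_{n+1},\dots,S_N$.

As a function of $t_n$ in the closed lower half-plane, $X_n$ is analytic and bounded by 1, because $\operatorname{Im}G_n(0,0)>0$ there. Its mean over $t_n$ is its value at $-i\eta$, namely $X_{n-1}$. So $(X_n)$ is a martingale, and
$$\sum_{n=1}^N\mathbb E|X_n-X_{n-1}|^2\le1 .$$

**Step 3: $X_n$ is insensitive to a typical site of $S_n$.** Let $u\in S_n$, and let $\mathbb E_u$ denote expectation given that u is good. Replace $V_u$ by an independent sample $V_u+\Delta$ from $q_u$. Denote the resulting quantities by primes; they have the same conditional law as the unprimed ones.

For every k, the rank-one resolvent identity gives
$$G_k(0,0)-G_k'(0,0)=\Delta\,G_k(0,u)G_k'(u,0),\qquad G_k(u,0)=(1+\Delta G_k(u,u))\,G_k'(u,0).$$
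Since $G_k$ is a symmetric matrix, these imply
$$G_k(u,0)^2=\big(G_k(0,0)-G_k'(0,0)\big)\big(\Delta^{-1}+G_k(u,u)\big). \tag{10}$$

In $G_{n-1}$ the good sites of $S_n$ are absorbing, so the Ward identity gives
$$\eta\|P_nG_{n-1}e_0\|^2\le\operatorname{Im}G_{n-1}(0,0).$$
Write Av for the uniform average over $1\le n\le N$ and $u\in S_n$. By (2),
$$\operatorname{Av}\mathbb E_u|G_{n-1}(u,0)|^2\lesssim(\eta\ell)^{-1}=1/N .$$

We have $|X_{n-1}-X'_{n-1}|\le|\Delta|\,|G_{n-1}(u,0)|\,|G'_{n-1}(u,0)|$ and $\mathbb E_u|\Delta|\lesssim1$. By Cauchy–Schwarz,
$$\operatorname{Av}\mathbb E_u|X_{n-1}-X_{n-1}'|^{1/2}\lesssim N^{-1/2}.$$
Step 2 controls both $X_n-X_{n-1}$ and $X_n'-X_{n-1}'$. The triangle inequality therefore gives
$$\operatorname{Av}\mathbb E_u|X_n-X_n'|^{1/2}\lesssim N^{-1/4}.$$

**Step 4: insensitivity forces decay.** By (10), $|G_n(u,0)|^2=|X_n-X_n'|\,\Xi$, where
$$\Xi=|G_n(0,0)+i|\,|G_n'(0,0)+i|\,|\Delta^{-1}+G_n(u,u)| .$$
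By (2) and $q_u\le2A$, each of the three factors exceeds t with probability $\lesssim1/t$. Hölder's inequality gives $\mathbb E_u\Xi^{1/4}\lesssim1$. Then Cauchy–Schwarz and Jensen give
$$\operatorname{Av}\mathbb E_u|G_n(u,0)|^{1/4}\lesssim N^{-1/16}.$$

By Step 1, removing the conditioning and the shifts $t_1,\dots,t_n$ changes the expectation of $\min(1,|G_n(u,0)|)$ by $\lesssim1/N$. Hence, for some n,
$$\frac1\ell\sum_{u\in S_n}\mathbb E\min(1,|G_S(u,0)|)\lesssim N^{-1/16},$$
where the absorber S consists of the good sites of $S_{n+1},\dots,S_N$.

Let $M_0=\lfloor N^{1/32}\rfloor$. The block $S_n$ contains at least $\ell/(4M_0)$ disjoint intervals of $2M_0$ sites. On one of them the sum of these expectations is $\lesssim N^{-1/32}$. Let b be its midpoint, which is a deterministic cut with $0<b<y$. By (7), it is L-likely that $\|G_Se_0\|_b\le L^{-c_1}$, for some $c_1>0$.

**Step 5: removing the absorber.** Put $h=G_{<b}e_0$ and $M=L^\theta$. By (5) and both parts of Lemma 5, it is L-likely that
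$$|G(y,0)|\le\|GBh\|_{y+1/2}\le2M^\mu\|h\|_b\le8M^{2\mu}L^{-c_1}.$$
Take $\theta=c_1/(4\mu)$. ∎

**Corollary 7 (contraction).** *Fix K. Let $|b-b'|\ge L$ and $\varepsilon\ge L^{-K}$, and let f be a function of the entries that do not cross b. It is L-likely that $\|GBf\|_{b'}\le L^{-c}\|f\|_b$.*

*Proof.* Use Lemma 5(i) with $M=L^\theta$. For small θ, Proposition 6 and a union bound make it L-likely that $\max_{u\in J}\|Ge_u\|_{b'}\le L^{-c'}$, with c′ independent of θ. Then
$$\|GBf\|_{b'}\le(M^\mu L^{-c'}+M^{-\kappa})\|f\|_b .$$
Take θ small enough. ∎

## 5. Stability in ℓ²

**Proposition 8.** *Let Λ have left endpoint 0, and let E be real. Put $g=(H-E)^{-1}e_0$, and let $g_R$ be the same vector for H restricted to $[0,R]$. It is R-likely that*
$$\|g-g_R\|\le R^{-c}\|g\| .$$
*Consequently, for every finite admissible H and every x,*
$$\mathbb P(\|(H-E)^{-1}e_x\|>t)\lesssim t^{-c}. \tag{11}$$

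*Proof.* **Step 1.** We claim that, for any finite admissible H and any u, it is $\varepsilon^{-1}$-likely that
$$\varepsilon\|Ge_u\|^2=\operatorname{Im}G(u,u)\le\varepsilon^c .$$
Fold so that u = 0. Let $L=\lfloor\varepsilon^{-1/2}\rfloor$, $b=L+\frac12$ and $h=G_{<b}e_0$. Apply Proposition 6 to h, and then (5) and Lemma 5(i) with M a small power of L. It is L-likely that $|G(0,0)-h(0)|\le L^{-c}$.

By (3), the restricted matrix has an eigenvalue within $\varepsilon^{3/4}$ of E with probability $\lesssim\varepsilon^{1/4}$. The expected contribution of the other eigenvalues to $\operatorname{Im}h(0)$ is at most
$$A\int_{|v|>\varepsilon^{3/4}}\varepsilon v^{-2}\,dv=2A\varepsilon^{1/4}.$$
Markov's inequality proves the claim.

**Step 2.** Use Lemma 5(i) with M a small power of $1/\varepsilon$, and apply Step 1 to each $u\in J$. We obtain $c_2>0$ with the following property. For any cut b and any f depending only on entries that do not cross b, it is $\varepsilon^{-1}$-likely that
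$$\|GBf\|\le\varepsilon^{-1/2+c_2}\|f\|_b. \tag{12}$$

**Step 3.** Suppose for now that $\Lambda\subset[0,2R]$. Put $\theta=c_2/4$ and $\varepsilon=R^{-1-\theta}$. Choose b uniformly from $\{\frac12,\dots,R-\frac12\}$, independently of H.

The average of $\|Ge_0\|_b^2$ over b is at most $C\|Ge_0\|^2/R$. So it is R-likely that $\|Ge_0\|_b\le R^{-1/2+\theta}\|Ge_0\|$. By Lemma 5(ii) with $S=\emptyset$, it is R-likely that $h=G_{<b}e_0$ satisfies $\|h\|_b\le R^\theta\|Ge_0\|_b$. Together with (5) and (12), this makes it R-likely that
$$\|Ge_0-h\|\le R^{(1+\theta)(1/2-c_2)-1/2+2\theta}\|Ge_0\|\le R^{-\theta}\|Ge_0\| .$$

By (3), it is R-likely that neither H nor its restriction to the left of b has spectrum within $R^{-1-\theta/2}$ of E. By the resolvent identity, replacing z by E then changes each of $Ge_0$ and h by at most $R^{-\theta/2}$ times its norm. Since $\|Ge_0\|\le\|g\|$,
$$\|g-g_{b-1/2}\|\le4R^{-\theta/2}\|g\| .$$

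**Step 4.** For general Λ, apply Step 3 to the restrictions to $[0,R]$ and $[0,2R]$, with the same b. It is R-likely that
$$\|g_{2R}-g_R\|\le4R^{-\theta/2}(\|g_R\|+\|g_{2R}\|).$$
Apply this at the scales $R,2R,4R,\dots$. The failure probabilities and the relative errors both form geometric series, and $g_{2^jR}=g$ for large j. This proves the first assertion.

That assertion and (3) make it R-likely that $\|g\|\le2\|g_R\|\le2R^2$. With folding, this gives (11). ∎

## 6. The path-sum: proof of Theorem 1(a)

Fold so that x = 0, and let L be the label of y. The case L = 0 follows from (11). For $L\ge1$, with g as in Proposition 8, we prove
$$\mathbb P(|g(L)|>tL^{-\alpha})\lesssim t^{-c}\qquad(t\ge1). \tag{13}$$
This gives (a) for any fixed $s<c$.

It suffices to prove (13) with $t^{-c}+L^{-c}$ on the right. Indeed, the extra term is harmless for $t\le L^{2\alpha}$. For $t>L^{2\alpha}$ we have $tL^{-\alpha}>\sqrt t$, and (11) applies.

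**Reduction to polynomial volume.** Let $R=L^K$, with $K\ge\alpha$ a large constant. By Proposition 8 and (11), it is L-likely that $\|g-g_R\|\le L^{-\alpha}$.

Put $\varepsilon=R^{-5}$. By (3), it is L-likely that the restriction to $[0,R]$ has no spectrum within $R^{-2}$ of E. Replacing E by z then changes its resolvent by at most $\varepsilon R^4\le L^{-\alpha}$. It therefore suffices to bound $G(L,0)$ for this restriction, which we again call H.

**The chain.** Let N be a constant chosen below, and let $\ell=\lfloor L/(N+1)\rfloor$. We may assume $\ell\ge\sqrt L>A$. The cuts $b_j=j\ell+\frac12$, for $1\le j\le N$, divide Λ into blocks $I_0,\dots,I_N$, with $0\in I_0$ and $L\in I_N$. Put $b_{N+1}=L+\frac12$.

Write $H=H^\circ+Y$, where Y contains the entries joining non-adjacent blocks. Then $H^\circ$ is admissible and block tridiagonal. Let $G^\circ$ be its resolvent. The path-sum (1) says that $G^\circ(L,0)=f_N(L)$, where
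$$f_0=F_0e_0,\qquad f_j=-F_jH_{j,j-1}f_{j-1}.$$

The vector $f_{j-1}$ depends only on entries to the left of $b_j$. Apply Corollary 7, at scale $\sqrt L$, to $H^\circ|_{I_0\cup\dots\cup I_j}$ with the cuts $b_j$ and $b_{j+1}$. It is L-likely that
$$\|f_j\|_{b_{j+1}}\le L^{-c_3}\|f_{j-1}\|_{b_j},$$
where $c_3>0$ does not depend on N. By Proposition 6, it is also L-likely that $\|f_0\|_{b_1}\le1$. Choose $N=\lceil\alpha/c_3\rceil$. Then it is L-likely that
$$|G^\circ(L,0)|\le L^{-\alpha}.$$

**Couplings that skip a block.** Put $\psi_u=G^\circ e_u$. The resolvent identity gives
$$G(L,0)=G^\circ(L,0)-\psi_L^TY\psi_0+\psi_L^TYGY\psi_0. \tag{14}$$

If $u<v$ lie in non-adjacent blocks, then $v-u\ge\max(\ell,v-L)\ge c(L+v)$. So Y is centred, and
$$\mathbb EY_{uv}^2\lesssim\omega(u)\omega(v),\qquad\text{where }\omega(u)=(L+u)^{-\alpha}.$$

Take D from Lemma 4 for $H^\circ$, and put $Z=\sum\omega(u)a_u$. Since $\mathbb EZ\lesssim\lambda L^{-\delta}$, it is L-likely that $Z\le L^{-\delta/2}$. Conditionally on $H^\circ$, (4) gives
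$$\mathbb E\|DYD\|^2\lesssim Z^2,\qquad\mathbb E\|DY\psi_u\|^2\lesssim ZL^{-\alpha}\|\psi_u\|^2,\qquad\mathbb E|\psi_L^TY\psi_0|^2\lesssim L^{-2\alpha}\|\psi_0\|^2\|\psi_L\|^2 .$$

By the first two bounds, it is L-likely that $\|DYD\|\le\frac12$ and that $\|DY\psi_u\|\le L^{-\alpha/2}\|\psi_u\|$ for u = 0 and u = L. Lemma 4 then bounds the last term of (14) by $2L^{-\alpha}\|\psi_0\|\|\psi_L\|$.

By the third bound, the middle term of (14) is at most $t^{1/4}L^{-\alpha}\|\psi_0\|\|\psi_L\|$ outside probability $\lesssim t^{-1/2}$.

Finally, $\|\psi_u\|\le\|(H^\circ-E)^{-1}e_u\|$. By (11), both $\|\psi_0\|$ and $\|\psi_L\|$ are at most $t^{1/4}$ outside probability $\lesssim t^{-c}$.

Altogether, $|g(L)|\le Ct^{3/4}L^{-\alpha}$ outside probability $\lesssim t^{-c}+L^{-c}$. This proves (13). ∎

## 7. Eigenvectors, spectrum and strips

**Proof of Theorem 1(b) and (c).** For $\tau\ge1$,
$$\mathbb E\sum_{|E_k|>\tau}\varphi_k(x)^2\le\tau^{-2}\,\mathbb E\|He_x\|^2\lesssim\tau^{-2}.$$
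For energies in $[-\tau,\tau]$ we use Lemma 3.

By Proposition 8 and folding, the expected mass of $g_E/\|g_E\|$ beyond distance R from x is $\lesssim R^{-c}$. The left side of (b) is therefore $\lesssim\tau^{-2}+\tau R^{-c}$. Take $\tau=R^{c/3}$.

For (c), the identity $\langle(H-E)e_x,g_E\rangle=1$ gives $\|g_E\|^{-1}\le|E|+\|He_x\|$. If $|E|\le\tau\le\sqrt t$, this is at most $2\sqrt t$ outside probability $\lesssim1/t$. Lemma 3 and (13) then give
$$\mathbb E\sum_k\varphi_k(x)^2\,\mathbf 1\{|\varphi_k(y)|>t(1+|x-y|)^{-\alpha}\}\lesssim\tau^{-2}+\tau t^{-c}.$$
Take τ to be a small power of t, and integrate in t, decreasing s if necessary. ∎

**Proof of Theorem 1(d).** Almost surely every column of H lies in ℓ². Let $\chi_n=\mathbf 1_{[-n,n]}$. Since α > 1, we have $\mathbb E\|(1-\chi_n)H\chi_n\|_{HS}^2\lesssim1$. By Fatou's lemma, these norms are almost surely bounded along a subsequence.

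If $H^*\psi=\pm i\psi$, taking the imaginary part of $\langle H\chi_n\psi,\psi\rangle$ gives
$$\|\chi_n\psi\|^2\le\|(1-\chi_n)H\chi_n\|\,\|\psi\|\,\|(1-\chi_n)\psi\| .$$
Along the subsequence this forces ψ = 0. So H is essentially self-adjoint, and $\chi_nH\chi_n\to H$ in the strong resolvent sense.

The norm $\|(H-E-i\varepsilon)^{-1}e_x\|$ increases as ε decreases, in finite or infinite volume. By (11), Fatou's lemma and monotone convergence, for small s and every E,
$$\mathbb E\lim_{\varepsilon\downarrow0}\|(H-E-i\varepsilon)^{-1}e_x\|^s\lesssim1 .$$
So, almost surely, this limit is finite for almost every E.

The Simon–Wolff theorem [13] states that, under this condition, the spectral measure of $e_x$ for $H+ve_xe_x^T$ is pure point for Lebesgue-almost every v. Since $V_x$ has a density and is independent of the other entries, the spectral measure of $e_x$ for H is almost surely pure point. This holds for every x. ∎

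**Proof of Theorem 2.** Label the site (n,a) by $nW+a$. The operator restricted to any finite range of columns is then admissible, with α = 2 and $A=C_\rho(1+W)^4$.

Let $Q_n$ be the $W\times W$ block, between columns n and 1, of the resolvent at E of the restriction to columns $1,\dots,n$. For $n=k\ell$, group the columns into k blocks of $\ell\ge2$ columns each. Adjacent blocks are coupled by the identity between their adjacent columns. The path-sum (1) therefore gives
$$Q_{k\ell}=\pm\,\Phi_{k-1}\cdots\Phi_0,$$
where $\Phi_j$ is the corner of $F_j$ between the last and first columns of block j. All the inverses involved exist almost surely, by (3).

By Theorem 1(a), $\mathbb E\|\Phi_j\|^s\le W^2A^C\ell^{-2s}$. Choose
$$\ell=\big\lceil(eW^2A^C)^{1/(2s)}\big\rceil .$$
Jensen's inequality gives $\mathbb E\log\|\Phi_j\|\le-1$, and hence $\mathbb E\log\|Q_{k\ell}\|\le-k$.

Let $\Psi_n$ be the $W\times W$ matrix solution of the eigenvalue equation with $\Psi_0=0$ and $\Psi_1=I$. Restricting that equation to columns $1,\dots,n$ gives $I=-Q_n^T\Psi_{n+1}$. The matrix $\Psi_{n+1}$ is a submatrix of the $2W\times2W$ transfer matrix $T_n$. So the W-th largest singular value of $T_n$ satisfies $s_W(T_n)\ge\|Q_n\|^{-1}$. Therefore
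$$\gamma_W(E)=\lim_{n\to\infty}\frac1n\,\mathbb E\log s_W(T_n)\ge\frac1\ell\ge c_\rho W^{-C'},$$
with C′ an absolute constant. ∎
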